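# Simple Triangulations in High Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budzinski and Louf found the local limit of uniform triangulations whose genus is proportional to their size when loops and multiple edges are allowed, and asked what happens when they are forbidden. We answer this question. Uniform simple triangulations converge to an explicit random simple triangulation of the plane, which we identify using the Schnyder peeling process. Uniform loopless triangulations converge to Curien's planar stochastic hyperbolic triangulations, which proves the conjecture of Benjamini and Curien in its original form. Both results hold on orientable and non-orientable surfaces, with exponential concentration of local statistics.

## 1 Introduction

This paper describes the neighbourhood of a typical face in a large random triangulated surface whose genus is proportional to its number of faces. A triangulation of a closed surface $\Sigma$ has an even number $2n$ of faces, and we call $n$ its *size*. It has $n+2-\gamma$ vertices, where $\gamma=2-\chi(\Sigma)$ is the *Euler genus*. As in [3], we speak of *type I* when loops and multiple edges are allowed, *type II* when loops are forbidden, and *type III* when the graph is simple. For $n\ge2$, the triangulations of type III are exactly the simplicial complexes homeomorphic to $\Sigma$.

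On the sphere, uniform triangulations converge locally to the uniform infinite planar triangulation (UIPT) of Angel and Schramm [3]. Curien [10], building on work of Angel and Ray [2], placed the type II UIPT in a family $(\mathbb T_\lambda)_{0<\lambda\le 2/27}$ of loopless triangulations of the plane. These have the following Markov property. There are constants $a_m$ such that, for every triangulated disc $t$ with perimeter $m+2$ and $|t|$ vertices,
$$\mathbf P(t\subset \mathbb T_\lambda)=a_m\lambda^{|t|}.\tag{1.1}$$
Benjamini and Curien conjectured that the $\mathbb T_\lambda$ are the local limits of uniform loopless triangulations of high genus [10]. Budzinski and Louf [8] proved the type I analogue on orientable surfaces, and Lions [12] extended their theorem to type I triangulations with boundaries. The question for types II and III is posed in the introduction of [8]. Type III is singled out there as the harder case, because the Markov property partly fails and even the definition of the limit was unclear.

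The failure is caused by *chords*, that is, non-boundary edges of a disc with both ends on its boundary. In a simple triangulation, the unexplored region may not duplicate a chord of the explored disc, so it does not depend on the perimeter alone (see also [2, Section 3.4]). The usual peeling process, which reveals one face at a time, creates a chord whenever it finds a new vertex.

Addario-Berry, Hogan, Michel and Scott [1] recently introduced a different exploration of infinite simple triangulations, adapted from algorithms of Schnyder [14] and Brehm [5], in order to construct infinite Schnyder woods. Their *Schnyder peeling process* turns around a boundary vertex until it first meets the boundary again, and they show that each step leaves a fresh copy of the half-planar UIPT. We discard the colours and keep the geometry: a Schnyder step turns a chordless disc into a chordless disc. It is therefore enough to ask for (1.1) on chordless discs. We call a random simple triangulation of the plane *Markovian* if it has this weaker property for some $\lambda>0$.

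**Theorem 1.1.** *For each $h\in(0,1/4]$ there is a Markovian simple triangulation $\mathbb S_h$ of the plane, with $\lambda=h(1-h)^3$, such that every chordless disc $t$ with perimeter $p$ and $v$ interior vertices satisfies*
$$\mathbf P(t\subset\mathbb S_h)=\lambda^{v}(1-h)^{p-4}\sum_{j=1}^{p-2}\left[\frac12\binom{2j}{j}-h\binom{2j}{j-1}\right]h^{j-1}.\tag{1.2}$$
*Every Markovian simple triangulation of the plane has the law of some $\mathbb S_h$.*

Our main result is that these are the local limits of random simplicial surfaces. Let $(\Sigma_n)$ be any sequence of closed connected surfaces, orientable or not, whose Euler genera satisfy $\gamma_n/2n\to\theta\in[0,1/2)$. Write
$$R(h)=\sum_{k\ge2}\frac{(1-4h)^k}{4k^2-1}.$$

**Theorem 1.2.** *A uniform rooted simple triangulation of $\Sigma_n$ of size $n$ converges locally to $\mathbb S_h$, where $h\in(0,1/4]$ is the unique solution of $\theta=3R(h)/(1-h)$.*

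The same proof settles the original conjecture.

**Theorem 1.3.** *A uniform rooted loopless triangulation of $\Sigma_n$ of size $n$ converges locally to $\mathbb T_\lambda$, where $\lambda=h/(1+2h)^3$ and $h\in(0,1/4]$ is the unique solution of $\theta=3R(h)/(1+2h)$.*

In fact, all but an exponentially small proportion of triangulations have nearly the limiting local statistics. Let $\mu_\rho(T)$ be the law of the ball of radius $\rho$ around a uniformly chosen root of a fixed triangulation $T$.

**Theorem 1.4.** *Let $\mathbf T_n$ be the random triangulation of Theorem 1.2 or 1.3, and let $\mu_\rho$ be the law of the ball of radius $\rho$ in its limit. For all $\rho$ and $\varepsilon>0$ there is $c>0$ such that, for large $n$,*
$$\mathbf P\big(d_{\mathrm{TV}}(\mu_\rho(\mathbf T_n),\mu_\rho)>\varepsilon\big)\le e^{-cn}.$$

Thus the limit is unchanged by conditioning on an event of probability $e^{-o(n)}$ that does not depend on the root. We also obtain an enumerative consequence.

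**Corollary 1.5.** *In either type, let $N(q)$ be the number of rooted triangulations of $\Sigma_n$ of size $q$. Then $N(n)/N(n+1)\to\lambda$.*

Several ingredients of the proof come from earlier work. Budzinski and Louf [8] bounded ratios of counts by removing vertices of small degree, exchanged two distant patches, and selected the parameter by Euler's formula. Lions [12] saw that short non-separating cycles can be excluded with only coarse counts, by cutting linearly many of them at once. Our concentration lemma is a one-sided version of Chatterjee's exchangeable pairs argument [9]. On the sphere, exponential concentration of patterns was proved by Budzinski [7].

Simplicity creates one further obstacle. A vertex of small degree cannot always be removed, as its neighbours may form a clique. We overcome this by first spreading out the vertices of large degree. We use neither the type I theorem nor the Goulden–Jackson recurrence on which [8] relies. The case $\theta=1/2$ is not treated.

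### 1.1 Outline

Section 2 contains definitions, classical enumerative facts and the Schnyder peeling step. In Section 3 we show that a Markovian triangulation is determined by its parameter, and we compute its mean inverse degree. In Section 4 we establish four properties of a uniform triangulation, each failing with exponentially small probability. In Section 5 we prove that any deterministic sequence with these properties has the required limit, and deduce the results above.

## 2 Preliminaries

We fix one of the types II and III, and all triangulations have this type unless stated otherwise. Proofs end with $\square$, and proofs of claims inside them with $\blacksquare$.

### 2.1 Triangulations and patterns

A *triangulation* is a connected surface, possibly infinite or with boundary, obtained by gluing triangles along their sides so that all degrees are finite. Cycles are simple and may have length two. A *flag* is a face with an ordering of its corners, so it has a first vertex and a first edge. A *rooted* triangulation has a distinguished flag. On an orientable surface, this amounts to choosing an orientation and an oriented edge.

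Triangulations are counted up to isomorphism. A closed triangulation of size $q$ has $12q$ flags, and hence at most $12q$ automorphisms. Roots can therefore be ignored in estimates with exponential error terms.

The ball $B_\rho$ consists of the faces having a vertex at distance less than $\rho$ from the first vertex of the root. *Local convergence* means convergence in law of every $B_\rho$. We write $\deg$ for the degree of the first vertex of the root.

A *pattern* is a finite rooted triangulation $t$ with non-empty boundary. It has $|t|$ vertices, of which $v(t)$ are interior. It *occurs* at a flag $f$ of $T$ if it embeds injectively in $T$ with its root at $f$, and such an embedding is unique. We write $t\subset T$ if $t$ occurs at the root, and $\pi_T(t)$ for the proportion of flags at which $t$ occurs.

A pattern is *admissible* if the type is II, or if the type is III and it has no chord. Replacing an occurrence of a pattern by an admissible pattern with the same boundary preserves the type. Indeed, no loop is created, and in type III every new edge has a new end. In both types, *Markovian* means that (1.1) holds for all admissible discs.

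Let $\Delta$ be the single face. Let $Y$ be the disc formed by three faces around a vertex of degree three, rooted at that vertex. Replacing $\Delta$ by $Y$ is called *stacking*. Note that $\pi_T(\Delta)=1$ for every $T$.

### 2.2 Triangulations of polygons

Let $\varphi_{m,j}$ count the triangulations of a fixed $(m+2)$-gon with $j$ interior vertices. A single edge counts as a triangulation of the $2$-gon, and in type III it is the only one. These numbers were found by Brown [6] in type III and Mullin [13] in type II; see also [11]. For fixed $m\ge1$, and also for $m=0$ in type II,
$$\varphi_{m,j}\sim c_m\lambda_c^{-j}j^{-5/2}\quad(j\to\infty),\tag{2.1}$$
where $c_m>0$, and $\lambda_c$ is $27/256$ in type III and $2/27$ in type II.

We parametrise $\lambda\in(0,\lambda_c]$ by $h\in(0,1/4]$, setting
$$\lambda=h\beta^{-3},\qquad \beta=\begin{cases}(1-h)^{-1}&\text{in type III,}\\ 1+2h&\text{in type II.}\end{cases}$$
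With $\mathrm{Cat}_m$ the Catalan numbers, the enumeration then reads
$$Z_m:=\sum_j\varphi_{m,j}\lambda^j=\beta^{2m+1}(\mathrm{Cat}_m-h\,\mathrm{Cat}_{m+1}).\tag{2.2}$$
Under the change of variables $\beta^2x=z=s(1-s)$, this becomes
$$F(x):=\sum_m Z_mx^m=\beta Q,\qquad Q=\frac{1-s-h}{(1-s)^2}.$$

Formula (2.2) can also be checked directly. The series $F$ is determined by $F=1+xF\,\frac{xF-\lambda F(\lambda)}{x-\lambda}$ in type III, and by $F=1+xF^2+\lambda(F-Z_0)/x$ in type II. Both equations reduce to $z^2Q^2+(h-(1+2h)z)Q+z-h+h^2=0$.

We will need two further identities. Expanding gives
$$h-(1+2h)z+2z^2Q=(1-2s)(h-z).\tag{2.3}$$
With $y=1-4h$, partial fractions give
$$I(h):=\int_0^h\frac{h\,ds}{h-s+s^2}=\frac{1-y}{2}\sum_{k\ge0}\frac{y^k}{2k+1}=\frac16+\frac{4h}3-R(h).\tag{2.4}$$

### 2.3 The Schnyder peeling step

We recall the step from [1, Section 3.2]. Let $t$ be a chordless disc in a simple triangulation of the plane, with boundary $v_0,v_1,\dots,v_{m+1}$. Turn around $v_0$ outside $t$, starting from $v_0v_1$, until reaching another edge $v_0v_c$ that ends on the boundary of $t$. Here $2\le c\le m+1$. Let $u_1,\dots,u_k$ be the neighbours passed on the way, and add the $k+1$ faces passed to $t$.

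Two regions remain. The *left* region is bounded by $v_0,v_c,\dots,v_{m+1}$, and the *right* region by $v_1,\dots,v_c,u_k,\dots,u_1$. Either may be a single edge. Exactly one of them is finite, and we add it as well. We call this a *left step* or a *right step* accordingly. The two regions have perimeters $\ell+2$ and $r+2$, where
$$\ell\ge0,\qquad 0\le k\le r,\qquad \ell+r-k+1=m.\tag{2.5}$$

**Lemma 2.1.** *For each triple satisfying (2.5), the outcomes of a step from $t$ are as follows.*

- *If $r\ge1$, there is one left step for each triangulation of the $(\ell+2)$-gon, and its outcome has perimeter $r+2$.*
- *If $\ell\ge1$, there is one right step for each triangulation of the $(r+2)$-gon, and its outcome has perimeter $\ell+2$.*

*Every outcome is a simple chordless disc. A simple triangulation of the plane that contains $t$ contains exactly one outcome.*

*Proof.* As $t$ is chordless, any edge of $t$ joining two vertices of the filled polygon is a side of that polygon. The same holds for the edges at $v_0$ added by the step, since $v_0$ does not lie on the right polygon. Hence every simple filling gives a simple disc.

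After a left step, $v_0$ is interior and the filling meets the new boundary only in $v_c$. After a right step, the $u_i$ are interior and the filling again meets the new boundary only in $v_c$. In both cases, the only edges joining two vertices of the new boundary are its sides.

Finally, each outcome contains all the faces inspected during its step, so it occurs exactly when the step produces it. $\square$

## 3 Markovian triangulations of the plane

Here we show that the parameter of a Markovian triangulation determines its law. Existence in type III will follow in Section 5. We first bound the parameter, without any assumption on the topology.

**Lemma 3.1.** *Suppose that a random rooted infinite triangulation $\mathbb T$ satisfies $\mathbf P(t\subset\mathbb T)=\lambda^{v(t)}$ for every disc $t$ of perimeter three. Then $\lambda\le\lambda_c$.*

*Proof.* Root an octahedron with two opposite faces removed, and fill one of the holes with an arbitrary triangulation. At most one of the resulting discs occurs at a given flag, since the root determines the position of the octahedral ring and hence the region it encloses. So $\sum_j\varphi_{1,j}\lambda^{j+3}\le1$, and (2.1) applies. $\square$

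Discs of perimeter three are admissible, and $t=\Delta$ gives $a_1=\lambda^{-3}$. The lemma therefore applies to every Markovian triangulation, and we may write $\lambda=h\beta^{-3}$.

### 3.1 Simple triangulations

**Proposition 3.2.** *A Markovian simple triangulation of the plane satisfies (1.2), its law is determined by $h$, and*
$$\mathbf E[1/\deg]=\frac16-\frac{R(h)}{1-h}.$$

*Proof.* Put $a_0=0$. Lemma 2.1 gives, for $m\ge1$,
$$a_m=\sum\lambda^k\,(Z_\ell\, a_r+a_\ell\, Z_r),\tag{3.1}$$
where the sum is over the triples in (2.5). Let $A(x)=\sum_m a_mx^m$. The case $m=1$ says that $A(\lambda)=a_1$, and (2.2) gives $F(\lambda)=Z_1$. For any series $b$ with non-negative coefficients and $b(\lambda)<\infty$, we have
$$\sum_{0\le k\le r}b_r\lambda^kx^{r-k}=\frac{xb(x)-\lambda b(\lambda)}{x-\lambda}$$
as power series in $x$. Thus (3.1) becomes
$$(x-\lambda)A=xF\,(xA-\lambda a_1)+xA\,(xF-\lambda Z_1),$$
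that is,
$$A\cdot\big(\lambda-(1+\lambda Z_1)x+2x^2F\big)=\lambda a_1xF.$$
Since $1+\lambda Z_1=(1-h)(1+2h)$, identity (2.3) shows that the bracket equals $\beta^{-3}(1-2s)(h-z)$. Therefore
$$A=a_1(1-h)\,\frac{h}{h-z}\cdot\frac{zQ}{1-2s}.\tag{3.2}$$
The last factor is
$$\frac{s}{1-2s}-\frac{hs}{(1-s)(1-2s)}=\sum_{j\ge1}\left[\frac12\binom{2j}j-h\binom{2j}{j-1}\right]z^j.$$
Extracting coefficients in (3.2) gives (1.2).

To see that the law is determined, start from the root face and perform Schnyder steps. Always take $v_0$ to be the boundary vertex that was discovered first, breaking ties by a fixed rule. Each step reveals a new face at $v_0$, so every vertex eventually becomes interior and the explored discs exhaust the plane. If $t$ is a possible disc after $i$ steps, then it is the explored disc exactly when it occurs at the root. Hence (1.2) determines the law of the whole exploration.

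Finally, $\deg=m+2$ exactly when the wheel with $m+2$ spokes occurs at the root. This wheel is chordless, so
$$\mathbf E[1/\deg]=\sum_{m\ge1}\frac{a_m\lambda^{m+3}}{m+2}=\lambda\int_0^\lambda xA(x)\,dx=\frac1{h(1-h)}\int_0^h\frac{s^2(1-s-h)}{h-s+s^2}\,ds.$$
The integrand equals $h^2/(h-s+s^2)-s-h$. The expectation is thus $(I(h)-3h/2)/(1-h)$, and (2.4) completes the proof. $\square$

### 3.2 Loopless triangulations

The first assertion below is due to Curien [10]. We repeat the short argument because we need the generating function.

**Proposition 3.3.** *A Markovian loopless triangulation of the plane has the law of $\mathbb T_\lambda$, and*
$$\mathbf E[1/\deg]=\frac16-\frac{R(h)}{1+2h}.$$

*Proof.* Reveal the face beyond one boundary edge of a disc, together with any finite region it encloses. This gives
$$a_m=\lambda a_{m+1}+2\sum_{i=0}^{m-1}Z_i\,a_{m-1-i}\qquad(m\ge0).$$
In particular $a_0=\lambda^{-2}$. The series $A(x)=\sum_{m\ge0}a_mx^m$ satisfies $A\cdot(\lambda-x+2x^2F)=\lambda a_0$, so by (2.3),
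$$A=\frac{\lambda^{-2}h}{(1-2s)(h-z)}.$$
Peeling repeatedly at the oldest boundary vertex shows, as before, that $\lambda$ determines the law. Since $\mathbb T_\lambda$ is Markovian, this is the law of $\mathbb T_\lambda$.

Let $v$ be the first vertex of the root. For a neighbour $u$, consider the union of all edges $vu$ and the finite regions they enclose. Any two of these sets are nested or meet only in $v$. The maximal ones alternate around $v$ with $p\ge2$ faces, which we call *main*. Together they form a wheel with $p$ spokes, in which each spoke has been replaced by a triangulation of the $2$-gon.

The probability that there are $p$ main faces and that the root lies in one of them is therefore $a_{p-2}\lambda^{p+1}Z_0^p$. A proportion $p/\deg$ of the flags with first vertex $v$ lie in main faces, and (1.1) does not depend on the root of $t$. It follows that
$$\mathbf E[1/\deg]=\sum_{p\ge2}\frac{a_{p-2}\lambda^{p+1}Z_0^p}{p}=\lambda\int_0^{\lambda Z_0}xA(x)\,dx=\frac1{1+2h}\int_0^h\frac{s(1-s)}{h-s+s^2}\,ds.$$
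This equals $(I(h)-h)/(1+2h)$, and we conclude by (2.4). $\square$

**Observation 3.4.** *Both $3R(h)/(1-h)$ and $3R(h)/(1+2h)$ are decreasing bijections from $(0,1/4]$ to $[0,1/2)$.*

Indeed, in terms of $y=1-4h$ they are positive combinations of the strictly increasing functions $y^k/(3+y)$ and $y^k/(3-y)$ respectively, and $R(0)=1/6$.

## 4 Triangulations of high genus

We now turn to finite triangulations. Fix $\alpha\in(0,1)$ such that $\gamma=\gamma_n\le(1-\alpha)n$ for large $n$, and write $\Sigma=\Sigma_n$. Throughout, $n$ is large and constants may depend on $\alpha$. Let $N(q)$ count the rooted triangulations of $\Sigma$ of size $q$, and let $\mathbf T_n$ be a uniform one of size $n$. An event is *exponentially unlikely* if its probability is at most $e^{-cn}$ for some $c>0$ and all large $n$.

### 4.1 Spreading vertices

Let $T$ be a closed triangulation of type I and size $q$, and let $K\ge2$. We construct a triangulation $T^K$ of the same surface as follows.

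At each vertex of degree at least $3K$, divide the cyclic sequence of edge-ends into at least three intervals, called *arcs*, of lengths between $K$ and $2K$. Replace the vertex by a cycle, called a *ring*, with one vertex for each arc. The ring bounds a new face, and each corner between two arcs becomes an extra side of the triangle containing it. Finally, *cone off* every ring and every enlarged triangle, by inserting a vertex joined to all its corners.

Write $\Psi(T)=\sum_v(\deg v-6K)^+$.

**Lemma 4.1.** *The triangulation $T^K$ has the following properties.*

1. *It has at most $14q/K$ new vertices, and $\Psi(T^K)\le6q/K$. It is loopless if $T$ is loopless, and simple if $T$ is simple.*
2. *Given $\varepsilon>0$, if $K$ is large then it arises from at most $e^{\varepsilon q}$ triangulations of size $q$.*
3. *If the dual graph of $T$ has girth greater than $4K$, then $T^K$ is simple and has at most $14q/K$ vertices in total.*

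*Proof.* There are at most $6q/K$ arcs, $6q/K$ enlarged triangles and $2q/K$ rings. Only the centres of rings can have degree above $6K$, and their degrees sum to the number of arcs. If $T$ is loopless, then every coned polygon has distinct vertices and no old edge is parallel to a ring edge. Distinct old vertices are never identified, so (1) follows.

For (2), we recover $T$ by specifying the at most $8q/K$ cone vertices and which of them are centres of rings. We then delete them and contract the rings.

For (3), every vertex of $T$ has degree greater than $4K$, and so is replaced. An arc is a non-backtracking walk along a face of the cubic dual graph. By the girth assumption, the concatenation of two consecutive arcs is a path. Hence no old edge becomes a loop or is parallel to a ring edge, and no coned polygon repeats a vertex.

Suppose that two old edges join the same two arcs. The union of these two dual paths has no cycle, so the paths share two consecutive edges. These two edges form a single corner of the dual map, and that corner is traversed only once by the facial walks. The arcs therefore coincide, a contradiction. $\square$

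### 4.2 Coarse counts and non-separating cycles

**Lemma 4.2.** *There are at most $g!\,e^{O(q)}$ rooted closed triangulations of type I with size $q$ and Euler genus $g$. Moreover, $N(n)\ge\gamma!\,e^{-O(n)}$.*

*Proof.* For the upper bound, delete the edges dual to a spanning tree of the dual graph. What remains is a one-face map, consisting of a spanning tree and $g$ further edges. There are $e^{O(q)}$ choices for the tree with its $2g$ extra half-edges, at most $4^gg!$ ways to pair these with or without twists, and $e^{O(q)}$ ways to triangulate the face.

For the lower bound, it suffices to construct simple triangulations. If $\gamma$ is bounded then one triangulation is enough, and it can be obtained by stacking. Otherwise, fix $K\ge19/\alpha$ and put $q=\gamma-2$.

By results of Bollobás [4] and Wormald [15], for large $q$ there are at least $c_K(6q)!/((3q)!\,2^{3q}6^{2q})$ connected labelled cubic graphs on $2q$ vertices with girth greater than $4K$, where $c_K>0$. This gives $q!\,e^{-O(q)}$ isomorphism classes. Embed each of them in an orientable surface using any rotation system, and let $T$ be the dual triangulation. It has $V_0\le 3q/(2K)$ vertices and Euler genus $\gamma-V_0$. By Lemma 4.1, $T^K$ is simple.

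Inside one face of $T^K$, take the connected sum with $V_0/2$ seven-vertex tori if $\Sigma$ is orientable, and with $V_0$ six-vertex projective planes otherwise. In the first case $V_0$ is even. We obtain a simple triangulation of $\Sigma$ with at most $19q/K\le\alpha n$ vertices. Stack inside the same original face until there are $n+2-\gamma$ vertices.

The cubic graph can be recovered from the result together with one of $e^{O(n)}$ markings, and the bound follows. $\square$

A family of disjoint cycles is *non-separating* if cutting along all of them leaves the surface connected. This holds whenever each member is crossed exactly once by a closed curve that avoids the other members. Let $\nu_L(T)$ be the largest size of a non-separating family of cycles of length at most $L$.

**Lemma 4.3.** *Fix $L$ and $\varepsilon>0$. Uniformly for $n\le q\le2n$, the number of rooted triangulations of $\Sigma$ of size $q$ with $\nu_L\ge\varepsilon n$ is at most $N(n)e^{-\omega(n)}$.*

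*Proof.* Let $k=\lceil\varepsilon n\rceil$, and take a non-separating family of $k$ such cycles, of which $j$ are two-sided. Cut along them and cone off the holes. The result is connected, has size $O(n)$, and has Euler genus $\gamma-k-j$.

To reverse the operation, we identify the cone vertices, pair up the $2j$ holes that came from two-sided cycles, and choose the gluings. There are $j!\,e^{O(n)}$ ways to do this. By Lemma 4.2, the number in question is at most
$$e^{O(n)}\sum_j(\gamma-k-j)!\,j!\le e^{O(n)}\frac{\gamma!}{k!}\le \frac{e^{O(n)}}{k!}N(n).\qquad\square$$

### 4.3 Vertices of degree three

We next compare triangulations of different sizes. It is important that the constant below does not depend on $\delta$.

**Lemma 4.4.** *There is a constant $C$ such that, for every sufficiently small $\delta>0$ and all large $n$, we have $N(n+k)\le C^kN(n)$, where $k=\lfloor\delta n\rfloor$.*

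*Proof.* Let $v$ be a vertex, and let $u_1,\dots,u_d$ be the other ends of its edges in cyclic order. Two non-consecutive positions $i,j$ *conflict* if $u_i=u_j$ (in type II), or if $u_iu_j$ is an edge (in type III).

Call $v$ *removable* if some position has no conflict. In that case we may delete $v$ and triangulate the resulting $d$-gon by a fan from that position, closing it up to an edge if $d=2$. This preserves the surface and the type, and increases $\Psi$ by at most $d$.

**Claim.** *If $v$ is not removable, then there are two cycles of length at most three, on the vertices $v,u_1,\dots,u_d$, that meet only at $v$ and cross there.*

*Proof of claim.* Choose a conflict $\{i,j\}$ spanning a shortest possible cyclic interval, and a position $i'$ strictly inside this interval. Then $i'$ conflicts with some $j'$. By minimality, $j'$ lies outside the closed interval and $u_{i'}\notin\{u_i,u_j\}$. The cycles $vu_iu_j$ and $vu_{i'}u_{j'}$, which have length two in type II, are as required. $\blacksquare$

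Put $D=\lceil12/\alpha\rceil$ and assume that $(4D+2)\delta\le\alpha/8$. Choose $K$ large in terms of $\delta$, and apply Lemma 4.1 to all triangulations of size $n+k$. We find $q_0\in[n+k,n+2k]$ such that at least $3^{-k}N(n+k)$ rooted triangulations of size $q_0$ have $\Psi\le k$.

For $n\le q\le q_0$, let $\mathcal F_q$ be the set of rooted triangulations of $\Sigma$ of size $q$ with $\Psi\le k+D(q_0-q)$. Consider $T\in\mathcal F_q$. It has at least $\alpha q$ vertices, so at least $\alpha q/2$ of them have degree at most $D$. The degrees exceeding $12K$ sum to at most $2\Psi(T)\le\alpha n/8$. Hence at least $3\alpha q/8$ vertices have degree at most $D$ and no neighbour of degree above $12K$.

Suppose that at least $\alpha q/8$ of these are not removable. Then we can greedily choose $\varepsilon n$ such vertices with disjoint closed neighbourhoods, where $\varepsilon=\varepsilon(\alpha,K)>0$. The claim gives $\nu_3(T)\ge\varepsilon n$. By Lemma 4.3, all but $b=N(n)e^{-\omega(n)}$ members of $\mathcal F_q$ therefore have at least $\alpha q/4$ removable vertices of degree at most $D$.

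Root such a triangulation at a flag whose first vertex is one of these vertices, and whose first edge leads to a position without conflict. A proportion at least $\alpha/48$ of its flags qualify. Removal maps these rooted triangulations to $\mathcal F_{q-1}$, and it can be reversed from the new root and the value of $d\le D$. Consequently
$$|\mathcal F_{q-1}|\ge c\,(|\mathcal F_q|-b),\qquad c=\frac{\alpha}{48D}.$$
Iterating at most $2k$ times gives $N(n)\ge c^{2k}3^{-k}N(n+k)-2kb$. We may take $C=4/c^2$. $\square$

**Corollary 4.5.** *For some $\delta>0$, it is exponentially unlikely that $\pi_{\mathbf T_n}(Y)<\delta/3$.*

*Proof.* Let $k=\lfloor\delta n\rfloor$. Each vertex of degree three gives six occurrences of $Y$, so it suffices to bound the number $M$ of rooted triangulations of size $n$ with fewer than $k$ such vertices.

Stack in any $k$ faces of one of them. The result has at most $5k$ vertices of degree three, and so there are at most $2^{5k}$ possibilities for the set of stacked vertices. Thus
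$$M\binom{2n}k\le n^{O(1)}\,32^k\,N(n+k).$$
By Lemma 4.4, $M/N(n)\le n^{O(1)}(16C\delta)^k$, which is exponentially small once $\delta<1/(16C)$. $\square$

### 4.4 Exchanging patterns

Our last estimates come from changing a triangulation in two places while keeping its size. A *doubly rooted* triangulation is a triple $(T,f,f')$, where $T$ triangulates $\Sigma$ with size $n$ and $f,f'$ are flags.

**Lemma 4.6.** *Let $g_1,g_2$ be $[0,1]$-valued functions of an unrooted triangulation, and let $\Phi$ be an injection from a set $\mathcal A$ of doubly rooted triangulations to doubly rooted triangulations. Suppose that, for a constant $C_0$:*

- *in every $T$, a proportion at least $g_1(T)-C_0/n$ of the pairs of flags give elements of $\mathcal A$;*
- *in every $T$, a proportion at most $g_2(T)$ of the pairs of flags give elements of $\Phi(\mathcal A)$;*
- *applying $\Phi$ changes $g=g_1-g_2$ by at most $C_0/n$.*

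*Then, for every $\varepsilon>0$, the event $g(\mathbf T_n)>\varepsilon$ is exponentially unlikely.*

*Proof.* Let $0\le\xi\le n$. Summing $e^{\xi g}$ over $\mathcal A$ and over $\Phi(\mathcal A)$ gives
$$\mathbf E\big[(g_1-C_0/n)e^{\xi g}\big]\le e^{C_0\xi/n}\,\mathbf E\big[g_2e^{\xi g}\big].$$
As $g_2\le1$, it follows that $\mathbf E[ge^{\xi g}]\le C_1\frac{1+\xi}{n}\mathbf E[e^{\xi g}]$ for a constant $C_1\ge1$. Integrating in $\xi$, we obtain
$$\log\mathbf E[e^{\xi g}]\le C_1(\xi+\xi^2/2)/n.$$
We may assume $\varepsilon\le1$, and Markov's inequality with $\xi=\varepsilon n/(2C_1)$ gives the result. $\square$

An *exchange* is a quadruple of patterns $(t,u;t',u')$ with the following properties. The patterns $t$ and $t'$ triangulate the same surface and agree on its boundary, and so do $u$ and $u'$. Both $t'$ and $u'$ are admissible. Finally, $v(t)+v(u)=v(t')+v(u')$.

Let $d_k(T)$ and $d_{>k}(T)$ be the proportions of flags whose first vertex has degree $k$ and degree greater than $k$, respectively.

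**Corollary 4.7.** *For every exchange, every $k\ge2$ and every $\varepsilon>0$, each of the following is exponentially unlikely for $T=\mathbf T_n$:*
$$\pi_T(t)\pi_T(u)>\pi_T(t')\pi_T(u')+\varepsilon,\qquad\qquad d_{>k}(T)\,\pi_T(Y)>d_{k+2}(T)+\varepsilon.$$

*Proof.* For the first event, let $\mathcal A$ consist of the triples in which $t$ occurs at $f$ and $u$ occurs at $f'$, with no common face. Let $\Phi$ replace these occurrences by $t'$ and $u'$. This is injective, and preserves the surface, the size and the type.

A face lies in a bounded number of occurrences of any fixed pattern. Hence only $O(n)$ pairs of occurrences overlap, and $\Phi$ changes each of the four densities by $O(1/n)$. Lemma 4.6 applies.

For the second event, suppose that the first vertex of $f$ has degree greater than $k$, and consider $k$ consecutive faces around it starting at $f$. Suppose also that $Y$ occurs at $f'$ and uses none of these faces. Merge the $k$ faces into a $(k+2)$-gon, cone it off, and replace $Y$ by $\Delta$. The new roots are a corresponding flag at the cone vertex, which has degree $k+2$, and a flag of the new copy of $\Delta$.

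This is again injective. It creates no loop, and in type III it creates no multiple edge because the polygon has distinct vertices. It changes a bounded number of degrees by bounded amounts, so Lemma 4.6 applies. $\square$

## 5 The local limit

The rest of the argument is deterministic. Let $T_n$ be a triangulation of $\Sigma_n$ of size $n$, for $n$ in an infinite set. We call the sequence *regular* if:

- **(R1)** $\nu_L(T_n)=o(n)$ for every $L$;
- **(R2)** $\liminf\pi_{T_n}(Y)>0$;
- **(R3)** $\pi_{T_n}(t)\pi_{T_n}(u)\le\pi_{T_n}(t')\pi_{T_n}(u')+o(1)$ for every exchange;
- **(R4)** $d_{>k}(T_n)\pi_{T_n}(Y)\le d_{k+2}(T_n)+o(1)$ for every $k\ge2$.

**Proposition 5.1.** *A regular sequence, rooted at uniform flags, converges locally to a Markovian triangulation of the plane. Its parameter $h$ solves the equation of Theorem 1.2 in type III, and that of Theorem 1.3 in type II.*

The proof has five steps. We show that subsequential limits exist, that they satisfy (1.1), that they are planar, and that they have one end. Euler's formula then selects the parameter.

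### Step 1: Tightness

Given any subsequence, pass to a further one along which all the densities converge. Denote the limits by $\pi(t)$, $d_k$ and $d_{>k}$, and put $\lambda=\pi(Y)>0$. By (R4), $\lambda d_{>k}\le d_{k+2}$. Since $\sum_kd_k\le1$, it follows that $d_{>k}\to0$.

For a set $S$ of vertices of $T_n$, let $\mathrm{vol}(S)$ be the proportion of flags whose first vertex lies in $S$. The set of neighbours of $S$ has volume at most $d_{>k}(T_n)+k\,\mathrm{vol}(S)$ for every $k$. So sets of small volume have neighbourhoods of small volume. Iterating $\rho$ times, we see that $B_\rho$ is unlikely to contain a vertex of large degree.

Thus every ball is tight. Along a further subsequence, $T_n$ converges locally to a random infinite triangulation $\mathbb T$, and $\mathbf P(t\subset\mathbb T)=\pi(t)$.

We record a way of transferring events back to $T_n$.

**Observation 5.2.** *Let $E$ be an event determined by a ball. Suppose that, with probability at least $\varepsilon$, the event $E$ holds in $\mathbb T$ and $B_{2\rho+1}$ has at most $M$ faces. Then, for large $n$, there are at least $\varepsilon n/M$ flags of $T_n$ at which $E$ holds and whose balls of radius $\rho$ are disjoint.*

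Indeed, at least $6\varepsilon n$ flags satisfy both conditions, and choosing one of them rules out at most $6M$.

### Step 2: The Markov property

Let $t$ and $t'$ be admissible patterns on the same surface and with the same boundary. If $v(t')=v(t)$, then (R3) for $(t,\Delta;t',\Delta)$ and for its reverse gives $\pi(t')=\pi(t)$. If $v(t')=v(t)+1$, then $(t,Y;t',\Delta)$ and its reverse give $\pi(t')=\lambda\pi(t)$.

Stacking preserves admissibility, so $\pi(t)\lambda^{-v(t)}$ depends only on the surface and its boundary. In particular, (1.1) holds for all admissible discs, and $\lambda\le\lambda_c$ by Lemma 3.1.

If $t$ is not admissible, (R3) still gives $\pi(t)\le\pi(t')$ when $t'$ is admissible and $v(t')=v(t)$. This has the following consequence.

**Lemma 5.3.** *Let $\mathcal W_L$ be the set of annular patterns whose two boundary cycles have length at most $L$ and whose root has its first edge on the boundary. Then $\sum_{w\in\mathcal W_L}\pi(w)<\infty$.*

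*Proof.* For each pair of perimeters, there are admissible annuli with any sufficiently large number of interior vertices. Hence $\pi(w)\le C_L\lambda^{v(w)}$ for all $w\in\mathcal W_L$.

Coning off the boundary that does not contain the root edge turns $w$ into a disc with a marked interior vertex. By (2.1), there are $O(j^{-3/2}\lambda_c^{-j})$ members of $\mathcal W_L$ with $j$ interior vertices. As $\lambda\le\lambda_c$, the sum converges. $\square$

### Step 3: Planarity

Suppose that, with positive probability, $\mathbb T$ has a non-separating cycle. Then for some $\rho$ and $M$, with positive probability, $B_\rho$ contains a cycle and a closed curve crossing it exactly once, while $B_{2\rho+1}$ has at most $M$ faces. Observation 5.2 gives linearly many disjoint balls of this kind in $T_n$. Their cycles form a non-separating family, contradicting (R1).

So almost surely every cycle of $\mathbb T$ separates. A pattern that does not embed in the plane contains a cycle that some closed curve crosses an odd number of times. Hence every such pattern has $\pi(t)=0$.

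### Step 4: One-endedness

**Lemma 5.4.** *Almost surely, every cycle of $\mathbb T$ has a finite side.*

*Proof.* Suppose not. Then there are $L$, $\rho$ and $M$ such that, with positive probability, $B_\rho$ contains a cycle of length at most $L$ with two infinite sides, while $B_{2\rho+1}$ has at most $M$ faces.

Call a two-sided cycle *$K$-wide* if, on each side, at least $K$ faces can be reached without crossing it. This is a local property. By Observation 5.2, there is $\eta>0$, independent of $K$, such that for every $K$ and all large $n$, $T_n$ contains at least $\eta n$ disjoint $K$-wide cycles of length at most $L$.

Fix $j$ and take $K\ge20j/\eta$. Cut $T_n$ along these cycles. Let $H$ be the connected multigraph with a node for each piece and an edge for each cycle. The edges outside a spanning tree of $H$ form a non-separating family, so there are $o(n)$ of them by (R1). In other words, $\sum_{p}(\deg_H p-2)\le o(n)$, where the sum is over the nodes.

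At most $2n/K$ pieces have $K$ or more faces, and these include all the leaves of $H$. The nodes of degree at least three therefore have total degree at most $6n/K+o(n)$. Call a node *plain* if it has degree two and its piece has fewer than $K$ faces. The nodes that are not plain have total degree at most $10n/K+o(n)$.

It follows that all but $10jn/K+o(n)$ oriented edges of $H$ are followed by $j$ distinct plain nodes in succession. So at least $\eta n$ oriented edges have this property. For each of them and each $i\le j$, the union of the next $i$ pieces is a pattern with two boundary cycles and fewer than $jK$ faces. Root it at a flag whose first edge lies on the initial cycle.

We have found at least $j\eta n$ distinct occurrences of patterns from a fixed finite set. By Step 3, only the annuli in this set have positive density. Hence
$$\sum_{w\in\mathcal W_L}\pi(w)\ge j\eta/12.$$
Since $j$ was arbitrary, this contradicts Lemma 5.3. $\square$

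By Step 3, the finite side of each cycle is a disc. Thus $\mathbb T$ is a simply connected non-compact surface, and so it is a triangulation of the plane.

### Step 5: The parameter

By Steps 2 and 4, $\mathbb T$ is a Markovian triangulation of the plane. For a uniform flag of $T_n$, the mean of $1/\deg$ is the number of vertices divided by $6n$. Therefore
$$\mathbf E[1/\deg]=\lim\frac{n+2-\gamma_n}{6n}=\frac16-\frac\theta3.$$
Propositions 3.2 and 3.3 give the stated equation for $h$. By Observation 3.4, this equation determines $h$, and $h$ determines the law of $\mathbb T$. All subsequential limits therefore agree, which proves Proposition 5.1. $\square$

### Proofs of the main results

Take $\varepsilon=1,1/2,1/3,\dots$ in Lemma 4.3 and Corollary 4.7, and include the event of Corollary 4.5. This gives countably many exponentially unlikely events $E_1,E_2,\dots$, and any sequence that eventually avoids each of them is regular.

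Now let $\mathcal B_n$ be sets of triangulations with $\mathbf P(\mathbf T_n\in\mathcal B_n)\ge e^{-o(n)}$, for $n$ in an infinite set. For every $i$ and all large $n$ in that set, some member of $\mathcal B_n$ avoids $E_1,\dots,E_i$. A diagonal choice gives a regular sequence with $T_n\in\mathcal B_n$.

*Proof of Theorem 1.1.* Given $h$, choose $\theta$ by Observation 3.4, and choose surfaces with $\gamma_n/2n\to\theta$. Let $\mathcal B_n$ contain all simple triangulations of $\Sigma_n$ of size $n$. The limit of the resulting regular sequence is Markovian with parameter $h$, and we call it $\mathbb S_h$. The remaining assertions follow from Lemma 3.1 and Proposition 3.2. $\square$

*Proof of Theorems 1.2, 1.3 and 1.4.* If Theorem 1.4 failed for some $\rho$ and $\varepsilon$, then the sets
$$\mathcal B_n=\{T:d_{\mathrm{TV}}(\mu_\rho(T),\mu_\rho)>\varepsilon\}$$
would have probability $e^{-o(n)}$ along a subsequence. They would then contain a regular sequence, contradicting Proposition 5.1. The root of $\mathbf T_n$ is uniform among its flags, so the ball of radius $\rho$ in $\mathbf T_n$ has law $\mathbf E[\mu_\rho(\mathbf T_n)]$. Theorems 1.2 and 1.3 follow. $\square$

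*Proof of Corollary 1.5.* Stacking in the root face is a bijection from rooted triangulations of size $n$ to those of size $n+1$ in which $Y$ occurs at the root. So $N(n)/N(n+1)$ is the probability that $Y$ occurs at the root of a uniform triangulation of $\Sigma_n$ of size $n+1$. By Theorems 1.2 and 1.3, this tends to $\lambda$. $\square$

## 6 Notation

| Symbol | Meaning | Section |
|---|---|---|
| $\gamma$, $\theta$ | The Euler genus, and the limit of $\gamma_n/2n$. | 1 |
| $\mathbb S_h$, $\mathbb T_\lambda$ | The Markovian simple and loopless triangulations of the plane. | 1 |
| $v(t)$, $\pi_T(t)$ | The number of interior vertices of a pattern, and its density in $T$. | 2.1 |
| $\Delta$, $Y$ | A single face, and three faces around a vertex. | 2.1 |
| $Z_m$, $F$ | The partition function of the $(m+2)$-gon, and its generating function. | 2.2 |
| $N(q)$ | The number of rooted triangulations of $\Sigma_n$ of size $q$. | 4 |
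| $T^K$, $\Psi$ | The spread triangulation, and the total excess of degrees over $6K$. | 4.1 |
| $\nu_L$ | The largest size of a non-separating family of cycles of length at most $L$. | 4.2 |
| $d_k$, $d_{>k}$ | The proportions of flags at vertices of degree $k$ and of degree above $k$. | 4.4 |
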